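\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\coCF}{\textit{coCF}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GG}{\mathcal{G}}
\DeclareMathOperator{\coW}{coW}
\DeclareMathOperator{\Hou}{Hou}
\DeclareMathOperator{\QAut}{QAut}

\title{Context-free co-word problems beyond the Higman--Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finitely generated group is \coCF\ if the words representing its nontrivial elements form a context-free language. Lehnert and Schweitzer proved that the Higman--Thompson groups are \coCF, and Lehnert's conjecture asserts that their finitely generated subgroups are the only \coCF\ groups. We extend the theorem of Lehnert and Schweitzer to a larger family of permutation groups and use it to disprove the conjecture. We also show that no \coCF\ group contains all the others.
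\end{abstract}

\section{Introduction}

Fix a finite generating set of a group $G$, closed under inversion. We write $W(G)$ for the language of words that represent the identity, and $\coW(G)$ for its complement, the \emph{co-word problem}. The group is called \coCF\ if $\coW(G)$ is context-free. Holt, Rees, R\"over and Thomas \cite{HRRT} introduced this class. They showed that it does not depend on the generators and that it is closed under several operations, among them finite direct products and passage to finitely generated subgroups.

The groups for which $W(G)$ is context-free are the virtually free groups \cite{MS,Dunwoody}. The search for a similar description of \coCF\ groups starts from the theorem of Lehnert and Schweitzer \cite{LS} that the Higman--Thompson groups $G_{n,r}$ are \coCF. All these groups embed in Thompson's group $V=G_{2,1}$. Lehnert \cite{Lehnert} conjectured that a certain group of quasi-automorphisms of a tree is a \emph{universal} \coCF\ group, meaning one in which every \coCF\ group embeds. By work of Bleak, Matucci and Neunh\"offer \cite{BMN}, his conjecture is equivalent to the statement that every \coCF\ group embeds in $V$.

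Possible counterexamples were proposed by Farley \cite{Farley} and by Berns-Zieve, Fry, Gillings, Hoganson and Mathews \cite{BFGHM}. Recently Jaspars \cite{Jaspars} and, independently, Bodart, D'Angeli, Perego and Rodaro \cite{BDPR} characterized the finitely generated subgroups of $V$ as the groups with a faithful context-free action. It is deduced in \cite{BDPR} that all groups previously known to be \coCF, including these candidates, embed in $V$. Nevertheless the conjecture is false.

\begin{theorem}\label{notV}
There is a \coCF\ group $G$ that contains every Higman--Thompson group and embeds in none of them. In fact, some nontrivial element of $G$ is killed by every homomorphism $G\to V$.
\end{theorem}

The conjecture cannot be repaired by replacing $V$ with another group, or even with an effective list of groups.

\begin{theorem}\label{nolist}
Let $U_1,U_2,\ldots$ be \coCF\ groups, given by a recursively enumerable list of context-free grammars for their co-word problems. Then some \coCF\ group embeds in none of the $U_i$.
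\end{theorem}

\begin{corollary}\label{nouniversal}
Every \coCF\ group $U$ is contained in a \coCF\ group that does not embed in $U$. In particular, there is no universal \coCF\ group.
\end{corollary}

In Section~\ref{defs} we attach a permutation group $\GG(\Lambda,M)$ containing $V$ to each finitely generated group $\Lambda$ with a finite normal subgroup $M$. In Section~\ref{positive} we show that its finitely generated subgroups are \coCF\ as soon as a pushdown automaton can tell the words for $M\setminus\{1\}$ from the words for $1$. That proof uses the method of cyclic permutations from \cite{LS}. The automaton need not decide anything about the other elements of $\Lambda$, and Section~\ref{amalgams} exploits this freedom to give examples in which $\Lambda$ is far from \coCF. Section~\ref{obstruction} develops an obstruction to embeddings, and Section~\ref{proofs} proves the results above. A further application is given in Section~\ref{further}.

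Groups act on the right, $g^h=h^{-1}gh$, and $[g,h]=g^{-1}h^{-1}gh$. For a language $K$ over the generators of a group, $\overline K$ is the set of elements represented by words of $K$. We freely use the standard closure properties of context-free languages \cite{Ginsburg}.

\section{Definition of the groups $\GG(\Lambda,M)$}\label{defs}

Let $Y$ be a finite alphabet with $n\geq2$ letters. A \emph{cone} is a set $uY^\NN$ with $u\in Y^*$. A \emph{prefix map} is a bijection between two clopen subsets of $Y^\NN$ given by finitely many rules $u\xi\mapsto v\xi$. The prefix maps from a union of $r$ disjoint cones to itself form the finitely generated group $G_{n,r}$, and $V$ is the group of prefix maps of $\{0,1\}^\NN$.

The group $V$ is simple \cite{Higman74}, and its elements supported on a given cone form a copy of $V$. Every proper cone has pairwise disjoint images under the powers of some element of $V$. Hence every point has infinite orbit under some element. By permuting three subcones of such a cone, we also see that $S_3\wr\ZZ\leq V$.

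Fix a letter $o\in Y$, and call a sequence \emph{finitary} if it has the form $uo^\infty$. As in \cite{LS}, a pushdown automaton can follow a finitary sequence while reading a word in finitely many prefix maps. It stores the shortest such $u$ with the first letter on top, and treats the bottom of the stack as a supply of letters $o$. Each input letter changes only a bounded part at the top of the stack.

Now let $\Gamma$ be a finitely generated group. Choose $Y$ and a labelling $\ell\colon Y\to\Gamma$ such that $\ell(o)=1$ and $\ell(Y)$ generates $\Gamma$ as a monoid. Put
\[
\ell(y_1\cdots y_k)=\ell(y_k)\cdots\ell(y_1),\qquad \ell(uo^\infty)=\ell(u).
\]
Every nonempty clopen set contains cones $uY^\NN$ with any prescribed value of $\ell(u)$. A prefix map $f$ has \emph{degree} $\gamma\in\Gamma$ if $\ell(\xi f)=\ell(\xi)\gamma$ for all finitary $\xi$ in its domain. It is \emph{neutral} if it has degree $1$. Degrees multiply under composition, and $\xi\mapsto w\xi$ has degree $\ell(w)$.

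\begin{definition}
Let $E$ be the set of sequences that do not begin with $o$. Let $A\leq G_{n,n-1}$ be the group of those prefix maps $E\to E$ that have a degree. We denote the degree homomorphism by $\varphi\colon A\to\Gamma$ and its kernel by $N$.
\end{definition}

The next two lemmas give an analogue of the Rips construction \cite{Rips} inside a Higman--Thompson group. The first uses an absorption argument going back to Cuntz \cite{Cuntz}.

\begin{lemma}\label{absorb}
The homomorphism $\varphi$ is onto. Moreover, there are a partition $E=E_0\sqcup E_1$ and neutral prefix maps $e_i\colon E\to E_i$.
\end{lemma}

\begin{proof}
Let $w\in Y^*$, and let $P$ be a nonempty clopen set disjoint from $wE$. Choose a cone $uY^\NN\subseteq P$ with $\ell(u)=\ell(w)$. The rules
\[
u\xi\mapsto uo\xi\quad(\xi\in Y^\NN),\qquad w\xi\mapsto u\xi\quad(\xi\in E),
\]
together with the identity on the rest of $P$, define a neutral prefix map $P\sqcup wE\to P$.

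Given $\gamma\in\Gamma$, choose a word $w$ beginning with $o$ such that $\ell(w)=\gamma$. We have just seen that $E\sqcup wE$ maps neutrally onto $E$. It also maps neutrally onto $wE$: apply the same observation to $P=wE$ and the empty word. So there is a neutral prefix map $wE\to E$. Preceding it by $\xi\mapsto w\xi$ gives an element of $A$ of degree $\gamma$.

Finally, take a neutral prefix map $f\colon E\sqcup oE\to E$, and put $\xi e_0=\xi f$ and $\xi e_1=(o\xi)f$.
\end{proof}

For binary words $u$, define $e_u$ recursively by $e_{ui}=e_ie_u$, starting from the identity for the empty word. Put $E_u=Ee_u$, so that $E_u=E_{u0}\sqcup E_{u1}$. Let an element of $V$ with rules $u\eta\mapsto v\eta$ act on $E$ by the maps $e_u^{-1}e_v\colon E_u\to E_v$. This does not depend on the choice of rules. Sending $\xi\in E$ to the binary sequence whose prefixes $u$ satisfy $\xi\in E_u$ gives an equivariant surjection $E\to\{0,1\}^\NN$, so the action is faithful. We thus regard $V$ as a subgroup of $N$, and we let $N_0\leq N$ be its normal closure in $A$.

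\begin{lemma}\label{split}
The homomorphism $A/N_0\to\Gamma$ induced by $\varphi$ has a homomorphic section.
\end{lemma}

\begin{proof}
We use a doubling argument of the kind familiar from mitotic groups \cite{BDH}. For $a,b\in A$ of equal degree, let $a\oplus b\in A$ act as $e_0^{-1}ae_0$ on $E_0$ and as $e_1^{-1}be_1$ on $E_1$. Then $\delta(a)=a\oplus a$ defines a degree-preserving endomorphism of $A$, and $j(k)=(k\oplus1)N_0$ defines a homomorphism $j\colon N\to A/N_0$.

For $k\in N$, the four elements
\[
k\oplus1,\qquad 1\oplus k,\qquad (k\oplus1)\oplus1,\qquad (1\oplus k)\oplus1
\]
are the copies $e_u^{-1}ke_u$ of $k$ for $u=0,1,00,01$. They are conjugate under $V$, hence equal modulo $N_0$. Since $k\oplus1$ commutes with $1\oplus k'$, the group $j(N)$ is abelian. We also obtain
\begin{equation}\label{double}
\delta(k)N_0=j(k)^2,\qquad j(\delta(k))=j(k)^2 .
\end{equation}

For $a\in A$, put $d(a)=a\delta(a)^{-1}\in N$ and $\psi(a)=j(d(a))^2\cdot\delta(a)N_0$. We have
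\[
d(ab)=ad(b)a^{-1}\cdot d(a),\qquad \delta(a)(k\oplus1)\delta(a)^{-1}=aka^{-1}\oplus1 .
\]
As $j(N)$ is abelian, it follows that
\[
\psi(a)\psi(b)=j(d(a))^2\,j(ad(b)a^{-1})^2\cdot\delta(ab)N_0=\psi(ab).
\]
For $k\in N$, equation \eqref{double} gives $j(d(k))=j(k)^{-1}$ and then $\psi(k)=1$. So $\psi$ factors through $A/N=\Gamma$. It preserves degrees, and therefore gives a section.
\end{proof}

\begin{definition}\label{defG}
Let $\Lambda$ be a finitely generated group with a finite normal subgroup $M$. Carry out the construction above for $\Gamma=\Lambda/M$, and put
\[
\widetilde A=\{(a,\lambda)\in A\times\Lambda:\varphi(a)=\lambda M\}.
\]
Let $\Omega$ consist of the finitary points of $E$ and one extra point $*$, with $\ell(*)=1$. Fix a finitary point $\omega\in E_1$ with $\ell(\omega)=1$. The group $\widetilde A$ acts faithfully on $\Omega\times\Lambda$ by
\[
(\xi,\mu)\cdot(a,\lambda)=
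\begin{cases}
(\xi a,\mu)&\text{if }\xi\neq *,\\
(*,\mu\lambda)&\text{if }\xi=*.
\end{cases}
\]
Let $\tau$ exchange $(*,\mu)$ and $(\omega,\mu)$ for every $\mu\in\Lambda$ and fix all other points. We define $\GG(\Lambda,M)=\langle\widetilde A,\tau\rangle$.
\end{definition}

The choices made here will not matter. The group $\GG(\Lambda,M)$ contains $V=V\times1$. It permutes the fibres $\{\xi\}\times\Lambda$, and so it also acts on $\Omega$.

\section{Finitely generated subgroups of $\GG(\Lambda,M)$ are \coCF\ when $M$ is separated}\label{positive}

\begin{definition}
A finite normal subgroup $M$ of a finitely generated group $\Lambda$ is \emph{separated} if some context-free language contains every word representing an element of $M\setminus\{1\}$ and no word representing $1$.
\end{definition}

For a language $L$, let $L^\circ=\{vu:uv\in L\}$. If $L$ is context-free, then so is $L^\circ$ \cite{Maslov}.

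\begin{theorem}\label{cocf}
If $M$ is separated in $\Lambda$, then every finitely generated subgroup of $\GG(\Lambda,M)$ is \coCF.
\end{theorem}

\begin{proof}
It suffices to treat $G=\langle X,\tau\rangle$, where $X\subseteq\widetilde A$ is finite and closed under inversion. By taking an inverse homomorphic image, we obtain a context-free language $K\subseteq X^*$ that contains all words whose second coordinates multiply to an element of $M\setminus\{1\}$, and none whose second coordinates multiply to $1$.

Let $w$ be a word over $X\cup\{\tau\}$. Write $a(w)\in A$ for the product of the first coordinates of its letters from $X$. The \emph{trajectory} of $\xi\in\Omega$ is the sequence of its images under the prefixes of $w$. If this trajectory avoids $*$, then
\begin{equation}\label{avoid}
(\xi,\mu)w=(\xi a(w),\mu).
\end{equation}
Let $w_*\in X^*$ consist of those letters from $X$ that are read while the trajectory of $*$ is at $*$. If $\lambda$ is the product of their second coordinates, then
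\begin{equation}\label{lamp}
(*,\mu)w=(*w,\mu\lambda).
\end{equation}
Finally, the function $I(\xi,\mu)=(\mu M)\ell(\xi)\in\Gamma$ satisfies
\begin{equation}\label{invariant}
I(pw)=I(p)\,\varphi(a(w))\qquad(p\in\Omega\times\Lambda),
\end{equation}
as one checks on single letters. Consider the languages
\[
L_0=\{w:a(w)\neq1\},\quad L_1=\{w:*w\neq *\},\quad L_2=\{w:*w=*,\ w_*\in K\}.
\]

\textbf{Step 1:} $\coW(G)=L_0\cup(L_1\cup L_2)^\circ$.

If $a(w)\neq1$, then $a(w)$ moves infinitely many finitary points, whereas only finitely many trajectories meet $*$. So $w\neq1$ by \eqref{avoid}. Words of $L_1$ are nontrivial, and so are words of $L_2$, by \eqref{lamp}. Their cyclic permutations represent conjugate elements, which are nontrivial too.

Conversely, suppose that $w\neq1$ and $a(w)=1$, and let $(\xi,\mu)$ be moved by $w$. By \eqref{avoid}, we can write $w=uv$ with $\xi u=*$. Then $w'=vu$ moves a point of the fibre over $*$, and $a(w')=1$. If $*w'\neq *$, then $w'\in L_1$. Otherwise $w'$ multiplies this fibre by some $\lambda\neq1$, and \eqref{invariant} shows that $\lambda\in M$. Hence $w'_*\in K$ and $w'\in L_2$.

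\textbf{Step 2:} $L_0$, $L_1$ and $L_2$ are context-free.

The language $L_0$ is an inverse homomorphic image of $\coW(G_{n,n-1})$, which is context-free by \cite{LS}.

A pushdown automaton can follow the trajectory of $*$ as described in Section~\ref{defs}, with the empty stack standing for $*$. This shows that $L_1$ is context-free. It shows the same for the language $R$ of words along which $*$ is left at the first letter and reached again for the first time at the last letter. Now $L_2$ is the union of the sets $R^*x_1R^*\cdots x_kR^*$ over all $x_1\cdots x_k\in K$. It is therefore context-free, by closure under substitution.
\end{proof}

\section{Groups with a separated subgroup}\label{amalgams}

From now on $M$ is the quaternion group of order $8$, and $z$ is its central involution. Note that $z=[m_1,m_2]$ for suitable $m_1,m_2\in M$.

\begin{definition}
Let $H=\langle S\mid r_1,\ldots,r_m\rangle$ be a finite presentation with freely nontrivial relators, and let $c$ be a word over $S^{\pm1}$. Let $F$ be the free group on $S$ and one further letter $y$. In $B=F\times M$, put
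\[
\rho_0=[c,y]z,\qquad \rho_i=r_i\quad(1\leq i\leq m).
\]
Take disjoint copies $H_0,\ldots,H_m$ of $H$, and let $c_i\in H_i$ be the copy of $c$. Define
\[
\Lambda(H,c)=\langle B,H_0,\ldots,H_m\mid [H_i,M]=1,\ c_i=\rho_i\ \ (0\leq i\leq m)\rangle .
\]
\end{definition}

A finite presentation of this group can be computed from that of $H$ and the word $c$. The image of $M$ is normal, and $z$ is central.

\begin{lemma}\label{dies}
Let $U$ be a group. If every homomorphism $H\to U$ kills $c$, then every homomorphism $\Lambda(H,c)\to U$ kills $z$. In particular, if $c=1$ in $H$, then $z=1$ in $\Lambda(H,c)$.
\end{lemma}

\begin{proof}
A homomorphism $\Lambda(H,c)\to U$ kills all $c_i$, hence all $\rho_i$. The images of the generators $S$ of $F$ thus satisfy the relations of $H$. So the element $c\in F$ is killed as well, and with it $z=[c,y]^{-1}\rho_0$.
\end{proof}

\begin{proposition}\label{separated}
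If $c$ has infinite order in $H$, then $M$ embeds in $\Lambda=\Lambda(H,c)$ as a separated subgroup.
\end{proposition}

\begin{proof}
Let $Q$ be the quotient of $B$ by the normal closure of $\rho_0,\ldots,\rho_m$. It is the HNN extension of $H\times M$ in which $y$ acts on $\langle c\rangle\times M$ by the automorphism that sends $c$ to $cz$ and fixes $M$ pointwise. So $M$ embeds in $Q$. Killing all $H_i$ defines a homomorphism $\pi\colon\Lambda\to Q$, and hence $M$ embeds in $\Lambda$.

Generate $\Lambda$ by generators of $B$, including letters for the $\rho_i^{\pm1}$, and by generators of the $H_i$. To \emph{convert} a word means to delete all its letters from the $H_i$ and to insert any number of letters $\rho_i^{\pm1}$ at arbitrary places. Let $K$ be the set of words that can be converted into a word whose value in $B$ lies in $M\setminus\{1\}$.

Since $B$ is virtually free, some pushdown automaton accepts the words over its generators that have value in $M\setminus\{1\}$. Let it ignore the letters from the $H_i$, and allow it at any time to act as if it had read a letter $\rho_i^{\pm1}$. It then accepts $K$, so $K$ is context-free. Conversion does not change the image under $\pi$, so no word of $K$ is trivial in $\Lambda$.

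It remains to show that $K$ contains all words for elements of $M\setminus\{1\}$. Each $\rho_i$ has infinite order modulo $M$. Thus $\Lambda$ is obtained by amalgamating $B$ with the groups $H_i\times M$ along the edge groups
\[
Z_i=\langle\rho_i\rangle\times M=\langle c_i\rangle\times M .
\]
Call a word a \emph{$B$-word} if it represents an element $b\in B$ in $\Lambda$ and can be converted into a word with value $b$. Call it an \emph{$i$-word} if it represents an element $(h,\mu)\in H_i\times M$ and can be converted into a word with value $\mu$. We show that every word $w$ representing an element of $B$ is a $B$-word, which will finish the proof.

Write
\[
w=w_0v_1w_1\cdots v_kw_k,
\]
where each $w_j$ is a $B$-word, each $v_j$ is an $i_j$-word, and $k$ is minimal. Such factorizations exist, since the $w_j$ may be empty and a single letter from $H_i$ is an $i$-word. Suppose that $k\geq1$. By the normal form theorem for graphs of groups \cite[I.5.2]{Serre}, a product of this shape lies in $B$ only in one of the following two cases.

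In the first case, some $v_j$ represents an element $c_i^e\mu$ of $Z_i$, where $i=i_j$. Convert $v_j$ into a word with value $\mu$ and append $\rho_i^e$. This shows that $v_j$, and hence $w_{j-1}v_jw_j$, is a $B$-word.

In the second case, $i_j=i_{j+1}=i$ for some $0<j<k$, and $w_j$ represents an element $\rho_i^e\mu$ of $Z_i$. Convert $w_j$ into a word with that value and append $\rho_i^{-e}$. This shows that $w_j$, and hence $v_jw_jv_{j+1}$, is an $i$-word.

Both cases contradict the minimality of $k$. So $k=0$, and $w$ is a $B$-word.
\end{proof}

\section{An obstruction to embeddings}\label{obstruction}

A \emph{linear set} in $\NN^d$ is a set $v+\sum_{p\in P}\NN p$, where $P\subseteq\NN^d$ is a finite set of \emph{periods} and $\NN$ includes $0$. The set $P$ is \emph{stratified} if each period has at most two nonzero coordinates, and no two periods have supports $\{i,k\}$ and $\{j,l\}$ with $i<j<k<l$.

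We use two classical facts about a context-free language $K$ and words $w_1,\ldots,w_d$. First, the \emph{exponent set}
\[
\{(n_1,\ldots,n_d)\in\NN^d:w_1^{n_1}\cdots w_d^{n_d}\in K\}
\]
is a finite union of linear sets, each with a stratified set of periods \cite[Theorem~5.4.2]{Ginsburg}. Second, by Parikh's theorem, a formula of Presburger arithmetic defining it can be computed from a grammar for $K$ \cite{Ginsburg,GS}. These facts were applied to groups in \cite{HRRT,Brough,KLZ}.

In the next two lemmas and in Proposition~\ref{alternative}, $U$ is a finitely generated group and $K$ is a context-free language containing $W(U)$.

\begin{lemma}\label{pump}
Let $(s_1,t_1),\ldots,(s_r,t_r)$ be pairs in $U$ with $[s_i,t_i]=1$. There are nonzero vectors $(a_i,b_i)\in\ZZ^2$ such that
\[
\langle s_1^{a_1}t_1^{b_1}\rangle\,\langle s_2^{a_2}t_2^{b_2}\rangle\cdots\langle s_r^{a_r}t_r^{b_r}\rangle\subseteq\overline K .
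\]
\end{lemma}

\begin{proof}
Choose words for the $s_i^{\pm1}$ and $t_i^{\pm1}$. Let $\mathcal E\subseteq\NN^{4r}$ be the set of exponents for which
\begin{equation}\label{testword}
\prod_{i=1}^r s_i^{n_{4i-3}}\,t_i^{n_{4i-2}}\,s_i^{-n_{4i-1}}\,t_i^{-n_{4i}}
\end{equation}
belongs to $K$. Let $\Delta\leq\QQ^{4r}$ be the subspace given by $n_{4i-3}=n_{4i-1}$ and $n_{4i-2}=n_{4i}$ for all $i$. Since $K\supseteq W(U)$, we have $\Delta\cap\NN^{4r}\subseteq\mathcal E$.

Let $x(k)\in\Delta$ be the point whose $2r$ free coordinates are $k,k^2,\ldots,k^{2r}$. A proper affine subspace of $\Delta$ contains only finitely many of these points. Pass to a subsequence that lies in one of the linear sets making up $\mathcal E$, and along which the coefficient of each period is constant or tends to infinity. Let $P$ be the stratified set of those periods whose coefficients tend to infinity, and let $T$ be its rational span. The differences of the remaining points $x(k)$ lie in $T$ and span $\Delta$, so $\Delta\subseteq T$. Moreover, for every $v\in\ZZ P$, we have $x(k)+v\in\mathcal E$ for all large $k$ in the subsequence.

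Form a graph on $\{1,\ldots,4r\}$ whose edges are the two-element supports of periods in $P$. Then $T$ is the direct sum of subspaces $T_C\leq\QQ^C$, one for each connected component $C$. Each $T_C$ has codimension at most one, because periods corresponding to the edges of a spanning tree of $C$ are linearly independent.

Fix $i$, abbreviate the indices $4i-3,\ldots,4i$ to $1,2,3,4$, and let $f_1,\ldots,f_4$ be the corresponding unit vectors. We claim that $T$ contains a nonzero vector of $\QQ f_1+\QQ f_2$. We know that $f_1+f_3$ and $f_2+f_4$ lie in $T$. If $1$ and $3$ are in different components, then $f_1\in T$. If $2$ and $4$ are in different components, then $f_2\in T$. In the remaining case, place the vertices in order on a line and draw the edges as semicircles above it. A path from $1$ to $3$ must meet a path from $2$ to $4$. Since $P$ is stratified, edges do not cross, so the paths share a vertex. Thus $1$ and $2$ lie in one component, and the claim follows from the bound on the codimension.

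After scaling, we have a nonzero vector $v_i\in\ZZ P$ with entries $a_i,b_i$ in positions $4i-3,4i-2$ and zeros elsewhere. For any integers $k_1,\ldots,k_r$, the point $x(k)+\sum k_iv_i$ lies in $\mathcal E$ for large $k$. The corresponding word \eqref{testword} represents $\prod_i(s_i^{a_i}t_i^{b_i})^{k_i}$.
\end{proof}

We next arrange that the cyclic subgroups can be used repeatedly and in any order.

\begin{lemma}\label{repeat}
Let $(s_1,t_1),\ldots,(s_m,t_m)$ be pairs in $U$ with $[s_j,t_j]=1$, and let $q\geq2$. There are nonzero vectors $(a_j,b_j)\in\ZZ^2$ such that $\overline K$ contains every product of at most $q$ factors, each of which is a power of one of the elements $s_j^{a_j}t_j^{b_j}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{pump} to the given list repeated $q^{m+1}$ times, and call each repetition a round. For an interval $J$ of rounds, let $T_j(J)\leq\QQ^2$ be the span of the vectors obtained for the copies of the $j$th pair in $J$. The number $\sum_j\dim T_j(J)$ lies between $m$ and $2m$.

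Start with the interval of all rounds and cut it into $q$ equal intervals. If the sum of dimensions is smaller for one of them, pass to that interval and repeat. This can happen at most $m$ times. So we reach an interval $J$ whose parts $J_1,\ldots,J_q$ satisfy $T_j(J_h)=T_j(J)$ for all $j$ and $h$.

Choose a nonzero vector $(a_j,b_j)\in T_j(J)$. Scale it so that, for every $h$, it is an integer combination of the vectors obtained for the $j$th pair in $J_h$. In the product of Lemma~\ref{pump}, the factors belonging to $J_h$ can then be made to multiply to any power of any one $s_j^{a_j}t_j^{b_j}$: use the copies of the $j$th pair and take the other factors to be trivial.
\end{proof}

\begin{definition}
A triple $(\alpha_0,\alpha_1,\alpha_2)$ of elements of a group is a \emph{witness} for an element $\sigma$ if
\begin{equation}\label{witness}
[\alpha_0^{-n}\alpha_1^{n},\ \alpha_0^{n}\alpha_2^{-n}]=\sigma\qquad\text{for all }n\geq1 .
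\end{equation}
We write $\sigma\perp\zeta$ if $\sigma$ has a witness $(\alpha_i)$ and $\zeta$ has a witness $(\beta_j)$ such that $[\alpha_i,\beta_j]=1$ for all $i,j$.
\end{definition}

Witnesses come from wreath products. Suppose that the conjugates $R^{s^k}$, $k\in\ZZ$, of a subgroup $R$ commute pairwise, and let $g,h\in R$. For the triple $(s,s^g,s^h)$, the two entries of the commutator in \eqref{witness} are $(g^{-1})^{s^n}g$ and $(h^{-1})^{s^{-n}}h$. Hence
\begin{equation}\label{wreathwitness}
(s,s^g,s^h)\text{ is a witness for }[g,h].
\end{equation}

The following alternative plays the part that supports and iterated commutators play in the non-embedding arguments of Bleak and Salazar-D\'iaz \cite{BS}. It needs no action of $U$.

\begin{proposition}\label{alternative}
Let $\sigma_1,\ldots,\sigma_k,\zeta\in U$ satisfy $\sigma_h\perp\zeta$ for all $h$. Then $\zeta\in\overline K$ or $\sigma_1\cdots\sigma_k\in\overline K$.
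\end{proposition}

\begin{proof}
For each $h$, the witnesses for $\sigma_h\perp\zeta$ give nine commuting pairs $(\alpha_i,\beta_j)$. Apply Lemma~\ref{repeat} to all $9k$ pairs, with $q=8k$. Fix $h$, and let $g_{ij}=\alpha_i^{a_{ij}}\beta_j^{b_{ij}}$ be the nine resulting elements.

Suppose that for every $j$ there is an $i$ with $a_{ij}=0$, and hence $b_{ij}\neq0$. Then for a suitable $n\geq1$, each $\beta_j^n$ is a power of some $g_{ij}$. By \eqref{witness}, $\zeta$ is a product of eight such powers, so $\zeta\in\overline K$.

Otherwise there is a $j$ with $a_{ij}\neq0$ for all $i$. For a suitable $n\geq1$, each $g_{ij}$ then has a power of the form $\alpha_i^n\beta_j^{d_i}$. Substitute these for the $\alpha_i^n$ in \eqref{witness}. The commutator does not change, since $\beta_j$ commutes with all $\alpha_i$. So $\sigma_h$ is a product of eight powers of the $g_{ij}$. If this case occurs for every $h$, then $\sigma_1\cdots\sigma_k\in\overline K$.
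\end{proof}

For an element $\zeta$ of an arbitrary group $U$, let $C(\zeta)$ be its centralizer and put
\[
D(\zeta)=\langle\sigma\in U:\sigma\perp\zeta\rangle .
\]
If $\sigma\perp\zeta$, then $\sigma$ commutes with $\zeta$, and $\sigma^g\perp\zeta$ for all $g\in C(\zeta)$. So $D(\zeta)$ is a normal subgroup of $C(\zeta)$. Also $\sigma^{-1}\perp\zeta$, because $(\alpha_0^{-1},\alpha_2^{-1},\alpha_1^{-1})$ is a witness for $\sigma^{-1}$.

\begin{definition}
Let $\Lambda$ be a finitely presented group and let $z\in\Lambda$. A group $U$ \emph{realizes $(\Lambda,z)$ at $\zeta$} if $\zeta\in U\setminus\{1\}$ and there is a homomorphism $\Lambda\to C(\zeta)/D(\zeta)$ sending $z$ to $\zeta D(\zeta)$.
\end{definition}

A realization is described by finitely many elements of $U$. These are $\zeta$, lifts to $C(\zeta)$ of the images of the generators of $\Lambda$, and elements $\sigma\perp\zeta$, with their witnesses, that express the values of the relators and of $z\zeta^{-1}$ as products. So a realization in $U$ already takes place in a finitely generated subgroup. Apart from $\zeta\neq1$, all conditions on these elements are equations. Hence, if a homomorphism $U\to U'$ does not kill $\zeta$, then $U'$ also realizes $(\Lambda,z)$.

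\begin{proposition}\label{obstruct}
Let $\Lambda$ be finitely presented and let $z\in\Lambda$.
\begin{enumerate}
\item[(a)] If $V$ realizes $(\Lambda,z)$, then some homomorphism $\Lambda\to V$ does not kill $z$.
\item[(b)] If a \coCF\ group realizes $(\Lambda,z)$, then $z\neq1$ in $\Lambda$.
\item[(c)] There is a procedure which, given a finite presentation of $\Lambda$, a word for $z$, and a context-free grammar for the co-word problem of a group $U$, halts if and only if $U$ realizes $(\Lambda,z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Suppose that $\sigma\perp\zeta$ in $V$. For a point $\xi=u0^\infty$, the words that fix $\xi$ form a context-free language containing $W(V)$. By Proposition~\ref{alternative}, $\xi$ is fixed by $\sigma$ or by $\zeta$. Such points are dense, so the open sets of points moved by $\sigma$ and by $\zeta$ are disjoint.

Let $P$ be the closure of the set of points moved by $\zeta$. A rule $u\eta\mapsto v\eta$ with $u\neq v$ has at most one fixed point, so $P$ is a finite union of cones. It is invariant under $C(\zeta)$ and fixed pointwise by $D(\zeta)$. Restricting to $P$ and extending by the identity defines a homomorphism $C(\zeta)/D(\zeta)\to V$ that sends $\zeta D(\zeta)$ to $\zeta$. Compose it with the realization.

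(b) Let $U$ be \coCF\ and let $\zeta\neq1$. The language $K=\{w:w\zeta^{-1}\in\coW(U)\}$ is context-free and contains $W(U)$, and $\overline K=U\setminus\{\zeta\}$. By Proposition~\ref{alternative}, $D(\zeta)\subseteq\overline K$. So $\zeta\notin D(\zeta)$, and $z$ has nontrivial image in $C(\zeta)/D(\zeta)$.

(c) Search through all finite tuples of words for a description of a realization as above. Each condition to be checked is an instance of the word problem of $U$, which the grammar solves, or an identity \eqref{witness}. To check \eqref{witness}, write the commutator as a product of eight powers with independent exponents, and append a word for $\sigma^{-1}$. Compute a Presburger formula for the set of exponents for which this word lies in $\coW(U)$. The identity holds if and only if this set contains no point $(n,\ldots,n)$ with $n\geq1$. That is decidable, since Presburger arithmetic is.
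\end{proof}

\section{There is no universal \coCF\ group}\label{proofs}

We now combine the construction with the obstruction.

\begin{proposition}\label{realize}
Let $H$ be finitely presented and let $c\in H$ have infinite order. Then there is a \coCF\ group that contains $V$ and realizes $(\Lambda(H,c),z)$.
\end{proposition}

\begin{proof}
Put $\Lambda=\Lambda(H,c)$. By Proposition~\ref{separated} and Theorem~\ref{cocf}, all finitely generated subgroups of $\GG=\GG(\Lambda,M)$ are \coCF. It suffices to show that $\GG$ realizes $(\Lambda,z)$ at $\zeta=(1,z)\in\widetilde A$. The required group is then generated by $V$ and the finitely many elements that describe the realization. Since $z$ is central in $\Lambda$, we have $\widetilde A\leq C(\zeta)$.

\textbf{Step 1:} $D(\zeta)$ contains $N_0\times1$.

Choose $t\in V$, supported on $E_1$, under which $\omega$ has infinite orbit. This is possible because it is possible for the image of $\omega$ in $\{0,1\}^\NN$. Then $*$ has infinite orbit under $s=\tau t\tau$. The group $1\times M$ is supported on the fibre over $*$. Its conjugates by the powers of $s$ are therefore supported on distinct fibres, and they commute pairwise. Since $z=[m_1,m_2]$, statement \eqref{wreathwitness} gives a witness for $\zeta$. Its entries are supported on the fibres over $*$ and over points of $E_1$.

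The elements of $V$ supported on $E_0$ form a group containing $S_3\wr\ZZ$. By \eqref{wreathwitness} again, this group contains a witness for some $\sigma\in V\setminus\{1\}$. The two witnesses have disjoint supports, so $\sigma\perp\zeta$.

Thus $D(\zeta)\cap V$ is a nontrivial normal subgroup of the simple group $V$, and $V\leq D(\zeta)$. As $\widetilde A$ projects onto $A$, the normal closure of $V$ in $\widetilde A$ is $N_0\times1$. This proves Step 1.

\textbf{Step 2:} The homomorphism $\Lambda\to C(\zeta)/D(\zeta)$.

Let $\psi\colon\Lambda/M\to A/N_0$ be the section from Lemma~\ref{split}. Then
\[
\lambda\longmapsto(\psi(\lambda M),\lambda)
\]
is a homomorphism $\Lambda\to\widetilde A/(N_0\times1)$, and it sends $z$ to the class of $\zeta$. By Step 1, the inclusion $\widetilde A\leq C(\zeta)$ induces a homomorphism from this quotient to $C(\zeta)/D(\zeta)$. The composition is the required realization.
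\end{proof}

\begin{proof}[Proof of Theorem~\ref{notV}]
Let
\[
H=\langle x_i\ (i\in\ZZ/4)\mid x_i^{x_{i+1}}=x_i^2\rangle
\]
be Higman's group, and let $c=x_0$. The generators of $H$ have infinite order \cite{Higman51}.

We recall why every homomorphism $H\to V$ is trivial. Suppose that $x^s=x^2$ in a \coCF\ group and that $x$ has infinite order. Then $s^{-n}xs^nx^{-k}$ is trivial exactly when $k=2^n$. This relation is not definable in Presburger arithmetic, a contradiction. So the image of each $x_i$ in $V$ has finite order $n_i$, and $n_i$ divides $2^{n_{i+1}}-1$. If not all $n_i$ equal $1$, let $p$ be the least prime dividing one of them, say $n_i$. The order of $2$ modulo $p$ divides $n_{i+1}$ and lies strictly between $1$ and $p$, contrary to the choice of $p$.

By Lemma~\ref{dies}, every homomorphism $\Lambda(H,c)\to V$ kills $z$. By Proposition~\ref{obstruct}(a), $V$ does not realize $(\Lambda(H,c),z)$. On the other hand, Proposition~\ref{realize} gives a \coCF\ group $G\geq V$ that realizes this pair at some $\zeta\neq1$. Every homomorphism $G\to V$ must therefore kill $\zeta$. Since each $G_{n,r}$ embeds in $V$, the group $G$ contains all of them and embeds in none.
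\end{proof}

The next argument follows the scheme by which Boone and Rogers \cite{BR} ruled out a universal finitely presented group with solvable word problem.

\begin{proof}[Proof of Theorem~\ref{nolist}]
Suppose that every \coCF\ group embeds in some $U_i$. By the Novikov--Boone theorem, there is a finitely presented group $J$ with unsolvable word problem. Put $H=J*\langle x\rangle$, with $x$ of infinite order. For a word $w$ in the generators of $J$, put $\Lambda_w=\Lambda(H,[w,x])$.

If $w\neq1$ in $J$, then $[w,x]$ has infinite order in $H$. By Proposition~\ref{realize}, the pair $(\Lambda_w,z)$ is realized by a \coCF\ group, and hence by some $U_i$. If $w=1$ in $J$, then $z=1$ in $\Lambda_w$ by Lemma~\ref{dies}. In that case no $U_i$ realizes $(\Lambda_w,z)$, by Proposition~\ref{obstruct}(b).

Run the procedure of Proposition~\ref{obstruct}(c) on $(\Lambda_w,z)$ for all $U_i$ in parallel. One of these computations halts if and only if $w\neq1$ in $J$. So $\coW(J)$ is recursively enumerable. Since $W(J)$ is recursively enumerable too, the word problem of $J$ is solvable, a contradiction.
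\end{proof}

\begin{proof}[Proof of Corollary~\ref{nouniversal}]
By Theorem~\ref{nolist}, applied to a constant list, some \coCF\ group $G$ does not embed in $U$. The \coCF\ group $U\times G$ has the required properties.
\end{proof}

\section{Another application and open questions}\label{further}

Wreath products of \coCF\ groups with virtually free top group are \coCF\ \cite{HRRT}. Lemma~\ref{repeat} shows that this fails for the top group $\ZZ^2$.

\begin{theorem}
If $R$ is a non-abelian group, then the restricted wreath product $R\wr\ZZ^2$ embeds in no \coCF\ group.
\end{theorem}

\begin{proof}
Suppose that it lies in a \coCF\ group $U$. Write $\ZZ^2=\langle s,t\rangle$, and choose $g_1,g_2\in R$ with $\zeta=[g_1,g_2]\neq1$. Let $K$ be the context-free language of words that do not represent $\zeta$. Apply Lemma~\ref{repeat}, with $q=16$, to the pair $(s,t)$ and its conjugates by $g_1$ and $g_2$. We obtain nontrivial $u_0,u_1,u_2\in\ZZ^2$ such that no product of sixteen powers of $u_0$, $u_1^{g_1}$ and $u_2^{g_2}$ equals $\zeta$.

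Choose powers $v_1,v_2$ of $u_0$, and replace $u_1,u_2$ by powers, so that the seven elements $1,v_1,u_1,u_1v_1,v_2,u_2,u_2v_2$ are distinct. The elements
\[
[v_i,u_i^{g_i}]=(g_i^{-1})^{v_i}\,g_i^{u_iv_i}\,(g_i^{-1})^{u_i}\,g_i\qquad(i=1,2)
\]
lie in the base group, and their supports meet only at the identity of $\ZZ^2$. Their commutator is therefore $\zeta$. It is a product of sixteen powers as above, a contradiction.
\end{proof}

The groups $\Hou(\ZZ^2)$ and $\QAut(\ZZ^2)$ of \cite{LS} contain the translations and the finitely supported permutations of $\ZZ^2$, and hence contain $S_3\wr\ZZ^2$. So they are not \coCF, contrary to a statement made without proof in the last section of the 2005 preprint of \cite{LS}. The main theorem of that paper is not affected.

Our counterexamples have torsion, and we have not shown that any of them is finitely presented. We do not know whether every finitely presented \coCF\ group, or every torsion-free one, embeds in $V$. Nor do we decide whether $\ZZ*\ZZ^2$ is \coCF. That group does not embed in $V$ \cite{BS}, but Theorem~\ref{notV} shows that this alone does not settle the question.

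\end{document}
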